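# Dressing Actions and Scattering Cosets for Sobolev Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Terng and Uhlenbeck showed that an open dense set of Schwartz potentials for the $n\times n$ ZS-AKNS hierarchy is a homogeneous space of a loop group, and that the flows on this set come from a Poisson dressing action. We remove the hypotheses of genericity, rapid decay and smoothness. For every non-scalar $a\in u(n)$ and every $s>-1/2$, the whole Sobolev space $H^s$ of potentials is a homogeneous space of an explicit group of meromorphic loops. The group of all entire loops that satisfy the reality condition and commute with $a$ acts on it continuously. Hence every positive flow, local or not, is globally well posed in $H^s$. The range $s>-1/2$ is sharp for every $a$.

**Table of Contents**

1. Introduction
2. Normalized eigenfunctions
3. Continuation to the half plane and a Liouville theorem
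4. Conservation laws
5. The dressing action
6. Positive flows and the moment map
7. Scattering cosets

## 1. Introduction

In the loop group picture of a soliton hierarchy, the phase space is a coset space of one group and the flows are orbits of another. The goal of this paper is to establish this picture for all potentials in every Sobolev space above the scaling exponent. We first fix notation and review what is known.

**• The ZS-AKNS hierarchy**

Let $a=\operatorname{diag}(ia_1,\dots,ia_n)$, where $a_1\le\dots\le a_n$ and $a_1<a_n$. Let $\mathcal U_a$ be the centralizer of $a$ in $u(n)$, and $\mathcal U_a^\perp$ its orthogonal complement. A matrix is *$a$-diagonal* if it commutes with $a$. We write $y=y^d+y^\perp$ for the corresponding splitting of a matrix, and $|y|$ for its Hilbert–Schmidt norm. Put
$$\mathcal H^s=H^s(\mathbb R,\mathcal U_a^\perp),\qquad \mathcal H^\infty=\bigcap_s\mathcal H^s,$$
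and let $\mathcal S_{1,a}$ be the space of Schwartz maps into $\mathcal U_a^\perp$.

The *normalized eigenfunction* $m=m_u(x,\lambda)$ of a potential $u$ is the solution of
$$m_x=\lambda[m,a]+mu \tag{1.1}$$
that is bounded in $x$ and tends to $I$ as $x\to-\infty$. For $u\in\mathcal H^\infty$ and $b\in\mathcal U_a$ there is an expansion $m^{-1}bm\sim\sum_{i\ge0}Q_{b,i}\lambda^{-i}$. The *$j$-th flow defined by $b$* is
$$u_t=[Q_{b,j+1},a]. \tag{1.2}$$
These flows include the focusing non-linear Schrödinger (NLS) and modified KdV equations, their matrix and higher order versions, and the $n$-wave equation. When $a$ has multiple eigenvalues they are in general non-local and do not commute.

The *reality condition* on a loop is $g(\bar\lambda)^*g(\lambda)=I$. Let $G_+$ be the group of entire loops that satisfy it. Let $H_+$ be the subgroup of $a$-diagonal elements, with the topology of locally uniform convergence. Let $G_-^m$ be the group of rational loops that satisfy the reality condition and equal $I$ at $\infty$.

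**• Generic potentials**

Building on the scattering theory of Beals and Coifman [BC], Terng and Uhlenbeck [TU1, Theorems 7.20, 8.1, 8.6] identified an open dense subset of $\mathcal S_{1,a}$ with a space of cosets $H_-f$. Here $f$ ranges over a group $D_-$ of meromorphic loops with smooth boundary values on the real axis. They showed that the subgroup of $H_+$ generated by exponentials of polynomials acts on this subset by dressing, that the action is Poisson, and that it generates the flows (1.2). Potentials with spectral singularities or with infinitely many eigenvalues are excluded.

**• Spectral singularities and rough potentials**

Zhou [Zh1] treated arbitrary spectral singularities for rapidly decaying potentials by enlarging the contour of the Riemann–Hilbert problem. Bijectivity of the scattering transform on weighted Sobolev spaces is proved in [Zh2] and [Li] for $2\times2$ and certain $3\times3$ systems. Without weights, the image of a discrete transform on a half line is described by Tsai [Ts] and by Alexis, Becker, Oliveira e Silva and Thiele [ABOT].

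Harrop-Griffiths, Killip and Vişan [HKV] proved that the scalar NLS and modified KdV equations are well posed in $H^s(\mathbb R)$ for $s>-1/2$. They used commuting flows [KV] and local smoothing. Klaus, Koch and Liu [KKL] treated the KdV hierarchy in $H^{-1}$.

For the higher flows of the scalar NLS hierarchy, the results of Grünrock [Gr] and Adams [Ad] require a regularity that grows with the order of the flow. So does the recent construction of Kotani, Wang, Xu and Zhang [KWXZ], which gives group actions for non-decaying data with $2N+1$ bounded derivatives and flows of order at most $N$.

**• The negative group**

Let $\mathcal B$ be the set of holomorphic functions $\theta$ on the upper half plane $\mathbb C_+$ such that $|\theta|\le1$ and $\theta(i\kappa)\to1$ as $\kappa\to+\infty$. By the canonical factorization (cf. [Ga]),
$$\log\frac1{|\theta(\lambda)|}=\sum_k\log\left|\frac{\lambda-\bar z_k}{\lambda-z_k}\right|+\int_{\mathbb R}\frac{2\operatorname{Im}\lambda}{|\lambda-t|^2}\,d\nu^0(t),$$
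where the $z_k$ are the zeros of $\theta$ and $\nu^0$ is a positive measure. Let $\nu_\theta$ be the sum of $\nu^0$ and point masses $\operatorname{Im}z_k$ at the $z_k$. Then $\nu_{\theta\theta'}=\nu_\theta+\nu_{\theta'}$. Put
$$\mathcal B^s=\Big\{\theta\in\mathcal B\ \Big|\ \int(1+|z|)^{2s}d\nu_\theta(z)<\infty\Big\}.$$

Let $D_-^s$ be the set of meromorphic maps $f$ on $\mathbb C\setminus\mathbb R$ that satisfy the reality condition and can be written on $\mathbb C_+$ as $f=F/\theta$, where $F$ is holomorphic and
$$|F|^2\le n,\qquad F(i\kappa)\to I,\qquad \theta,\ \det F\in\mathcal B^s .$$
We will see that $D_-^s$ is a group containing $G_-^m$. Let $H_-^s$ be its subgroup of $a$-diagonal elements.

**• Main results**

**1.1 Theorem.** *Let $s>-1/2$. Every $u\in\mathcal H^s$ has a normalized eigenfunction $m_u$, meromorphic in $\lambda\in\mathbb C\setminus\mathbb R$. Moreover:*

*(i) The map $u\mapsto H_-^s\,m_u(0,\cdot)$ is a bijection from $\mathcal H^s$ onto the coset space $H_-^s\backslash D_-^s$.*

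*(ii) Given $h\in H_+$ and $u\in\mathcal H^s$, there is a unique $h\natural u\in\mathcal H^s$ such that*
$$h\,m_u(x,\cdot)\in m_{h\natural u}(x,\cdot)\,G_+\quad\text{for all }x.$$
*This defines a continuous group action $H_+\times\mathcal H^s\to\mathcal H^s$. The union of the orbits through a bounded set is bounded.*

*(iii) If $u_0\in\mathcal H^\infty$, then $u(t)=e^{-b\lambda^jt}\natural u_0$ is the unique solution of (1.2) in $C^1(\mathbb R,\mathcal H^\infty)$ with $u(0)=u_0$. These flows preserve $\mathcal S_{1,a}$, and $\mu_u=\lim_{x\to+\infty}m_u$ is a moment map on all of $\mathcal S_{1,a}$.*

The moment map identities are stated in Proposition 6.3.

**1.2 Corollary.** *For every $a$, $b$, $j$ and every $s>-1/2$, the solution map of (1.2) on Schwartz data extends uniquely to a continuous flow $\mathbb R\times\mathcal H^s\to\mathcal H^s$ with bounded orbits.*

**1.3 Theorem.** *For every $a$ and every $s\le-1/2$, the second flow defined by $a$ on $\mathcal S_{1,a}$ is discontinuous at $(t,u)=(0,0)$ in the $H^s$ norm.*

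Theorem 1.3 is the known failure for NLS ([Ki], [HKV]), and we include its short proof. To our knowledge Theorem 1.1 is new even for $n=2$ and $s=0$, and Corollary 1.2 is new for the higher scalar flows and for the matrix flows in negative Sobolev spaces.

We treat only the real form $u(n)$, so defocusing equations are not covered. As in [KV], rough solutions are limits of smooth ones. We do not claim that they solve (1.2) as distributions.

**• Method**

Wedge products of the rows of $m_u$ are bounded by $1$. Hence $m_u$ is a quotient of bounded holomorphic functions, uniformly in $u$. An entire loop of this type is constant. This makes the factorization in (ii) unique and stable under limits, and it replaces all dispersive estimates.

Several tools are borrowed. Wedge products of eigenfunctions are classical [BDT]. The conservation laws of section 4 are $n\times n$ versions of those of Koch and Tataru [KT] and of Killip, Vişan and Zhang [KVZ]. The use of regularized flows and of uniform frequency tails follows [KV]. Lemma 2.2 (ii) is a splitting of Brezis–Lieb type [BL]. Explicit potentials on a half line with rational data, as in Lemma 7.2, are studied for two blocks in [FKKS].

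## 2. Normalized eigenfunctions

In this section we solve (1.1) for large $\lambda$ and study how the solution depends on $u$. From now on we fix
$$s>-\tfrac12,\qquad s_0=\min(s,0),\qquad -\tfrac12<\sigma<\tau<s_0 .$$
For $\kappa\ge1$ define norms by
$$\|f\|_{X_\kappa}^2=\frac1\kappa\int\Big(1+\frac{\omega^2}{\kappa^2}\Big)^{\sigma}|\hat f|^2d\omega,\qquad \|g\|_{Y_\kappa}^2=\kappa\int\Big(1+\frac{\omega^2}{\kappa^2}\Big)^{\sigma+1}|\hat g|^2d\omega,$$
and $\|z\|_{Z_\kappa}=\|z\|_\infty+\|z_x\|_{X_\kappa}$. The first norm decreases as $\kappa$ increases, and
$$\|f\|_{X_\kappa}^2\le\kappa^{-1-2t}\|f\|_{H^t}^2\qquad(\sigma\le t\le0). \tag{2.1}$$

We use the following facts, with constants independent of $\kappa$.

- $Y_\kappa\subset Z_\kappa$, and elements of $Y_\kappa$ vanish at $\pm\infty$.
- Multiplication by an element of $Z_\kappa$ is bounded on $X_\kappa$, $Y_\kappa$ and $Z_\kappa$.
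- The map $(g,f)\mapsto\int_{-\infty}^xgf$ is bounded from $Y_\kappa\times X_\kappa$ to $Z_\kappa$. Its values tend to $0$ at $-\infty$ and to $\int gf$ at $+\infty$.

To check these, rescale to $\kappa=1$. The space $H^{\sigma+1}$ is an algebra that multiplies $H^\sigma$, since $\sigma>-1/2$. An element of $Z_1$ is the sum of an element of $H^{\sigma+1}$ and a function with bounded derivatives of all orders. Cutting off to a half line is bounded on $H^{-\sigma}$, since $0<-\sigma<1/2$. The limits follow by density of test functions.

Let $\Sigma=\{\lambda:\ |\operatorname{Im}\lambda|>|\operatorname{Re}\lambda|,\ |\lambda|\ge1\}$. Solutions of (1.1) are understood to lie in $H^{\sigma+1}_{\rm loc}$.

**2.1 Proposition.** *There is $\epsilon_0>0$ with the following property. Suppose $\lambda\in\Sigma$, $\kappa=|\lambda|$ and $\|u\|_{X_\kappa}\le\epsilon_0$. Then there is a normalized eigenfunction $m=d(I+r)$, with $d$ $a$-diagonal and $r=r^\perp$. It is analytic in $(u,\lambda)$, and*
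$$\|r\|_{Y_\kappa}\le C\|u\|_{X_\kappa},\qquad\|d-I\|_{Z_\kappa}\le C\|u\|_{X_\kappa}^2. \tag{2.2}$$
*Every bounded solution of (1.1) is $cm$ with $c$ constant and $a$-diagonal. Moreover $\det m=1$, and $m$ satisfies the reality condition.*

PROOF. On off-diagonal matrices let $R_\lambda=(\partial_x+\lambda\operatorname{ad}a)^{-1}$. On the $(j,k)$ entry it is the Fourier multiplier $(i\omega+i(a_j-a_k)\lambda)^{-1}$, so it is bounded from $X_\kappa$ to $Y_\kappa$. The product $d(I+r)$ is a normalized eigenfunction if
$$r=R_\lambda\big(u+(ru)^\perp-(ru)^d\,r\big),\qquad d=I+\int_{-\infty}^x d\,(ru)^d. \tag{2.3}$$
The first equation is a contraction on a small ball of $Y_\kappa$. The second is then a linear contraction on $Z_\kappa$. This gives existence, analyticity and (2.2).

If $M$ is another solution, the product rule gives $Mm^{-1}=e^{-a\lambda x}ce^{a\lambda x}$ with $c$ constant. This is bounded only if $c$ is $a$-diagonal. The reality condition follows from this uniqueness. Finally $\det m$ is constant in $x$, because $\operatorname{tr}u=0$. ∎

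We call $\lambda\in\Sigma$ *large* if $|\lambda|$ exceeds a constant that depends only on the $H^\tau$ norms of the potentials involved. By (2.1), the proposition applies to large $\lambda$.

The limit $\mu=\mu_u=\lim_{x\to+\infty}m$ exists and is $a$-diagonal. Let $\Pi=\{p\mid a_p<a_{p+1}\}$. For $p\in\Pi$ let $\delta_p=\delta_p(u)$ be the leading $p\times p$ minor of $\mu$, and put $\delta_u=\prod_{p\in\Pi}\delta_p$. Let $\pi_p$ be the projection onto the first $p$ coordinates. Then (2.3) gives
$$\log\delta_p=\int\operatorname{tr}(\pi_p\,r\,u)\,dx, \tag{2.4}$$
first for test functions and then by density.

**2.2 Lemma.** *Suppose $u_k\to u$ weakly in $\mathcal H^\tau$. Then, for large $\lambda$:*

*(i) Along a subsequence, $m_{u_k}\to c(\lambda)\,m_u$ locally uniformly in $(x,\lambda)$, with $c$ $a$-diagonal.*

*(ii) $\delta_p(u_k)-\delta_p(u)\,\delta_p(u_k-u)\to0$.*

PROOF. By (2.2) and analyticity, a subsequence of $m_{u_k}$ converges locally uniformly, and weakly in $H^{\sigma+1}_{\rm loc}$. Since $u_k\to u$ strongly in $H^\sigma_{\rm loc}$, the limit is a bounded solution of (1.1). This proves (i).

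Put $v_k=u_k-u$. By (i), $r(v_k)\to0$ locally uniformly. By Proposition 2.1 with $\tau$ in place of $\sigma$, the $r(v_k)$ are bounded in $H^{\tau+1}$. So $r(v_k)\to0$ in $H^{\sigma+1}_{\rm loc}$, and $v_k\to0$ in $H^\sigma_{\rm loc}$.

Substitute $u+v_k$ and $r(u)+r(v_k)$ in the first equation of (2.3). Each error term contains one of $u,r(u)$ and one of $v_k,r(v_k)$. Approximating the fixed factor by a test function, we see that the errors tend to $0$ in $Y_\kappa$. Since the equation is a contraction, $r(u_k)-r(u)-r(v_k)\to0$ in $Y_\kappa$. The mixed terms in (2.4) tend to $0$ for the same reason, and (ii) follows. ∎

**2.3 Lemma.** *Let $u(t)$ be a $C^1$ path in $\mathcal H^\tau$, and let $\lambda$ be large. Suppose that at some time a bounded $B\in H^{\sigma+1}_{\rm loc}$ satisfies*
$$B_x-[B,a\lambda+u]=-\dot u,\qquad B(-\infty)=\xi,$$
*where $\xi$ is $a$-diagonal. Then $\dot m=\xi m-mB$ at that time.*

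PROOF. Differentiating (1.1) shows that $\dot m-\xi m+mB$ solves (1.1). It is bounded and tends to $0$ at $-\infty$, so it vanishes by Proposition 2.1. ∎

## 3. Continuation to the half plane and a Liouville theorem

We now bound $m$ on the whole upper half plane. No information about its poles or boundary values is needed.

**3.1 Theorem.** *Let $u\in\mathcal H^\tau$. Each $\delta_p$ extends to an element of $\mathcal B$. For each $x$, the function $\delta_u\,m_u(x,\cdot)$ extends holomorphically to $\mathbb C_+$, and each of its rows has norm at most $1$.*

PROOF. Suppose first that $u\in L^1\cap L^2$. Let $m_1,\dots,m_n$ be the rows of $m$. Fix $i$, and let $p$ be the number of indices $j$ with $a_j<a_i$. Then $p\in\Pi\cup\{0\}$, and we put $\delta_0=1$. For large $\lambda\in\mathbb C_+$ set
$$\alpha=m_1\wedge\dots\wedge m_p,\qquad\gamma=\alpha\wedge m_i,\qquad\beta=\delta_p\,m_{p+1}\wedge\dots\wedge m_n .$$
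Each of these satisfies an equation $\phi_x=\phi(i\lambda T+u')$. Here $u'$ is the skew-Hermitian operator induced by $u$ on the exterior power, and $T$ is a constant real diagonal matrix. Let $e$ be the corresponding wedge of standard basis vectors, so that $eT=0$.

For $\alpha$ and $\gamma$ we have $T\ge0$ and $\phi(-\infty)=e$. Hence
$$\phi(x)=e+\int_{-\infty}^x\phi(y)u'(y)\,e^{i\lambda T(x-y)}dy .$$
For $\beta$ we have $T\le0$, and $\phi(+\infty)=e$ because $\det\mu=1$. So there is a similar equation starting from $+\infty$.

These Volterra equations have bounded kernels for $\operatorname{Im}\lambda\ge0$. They extend $\alpha,\beta,\gamma$ holomorphically to $\mathbb C_+$ and continuously to its closure. The extensions vanish nowhere, since they are non-trivial solutions of linear differential equations. They tend to $e$ as $\lambda\to\infty$, by the Riemann–Lebesgue lemma, since $eu'$ has no component in $\ker T$. From $(|\phi|^2)_x=-2\operatorname{Im}\lambda\,\langle\phi T,\phi\rangle$ we get
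$$|\phi|\le1\ \text{ on }\mathbb C_+,\qquad|\phi|=1\ \text{ on }\mathbb R. \tag{3.1}$$

Identify the top exterior power with $\mathbb C$. Then $\alpha\wedge\beta=\delta_p$, so $|\delta_p|\le1$. Let $\zeta$ be a unit covector. Contracting $m_i\wedge\beta=0$ with $\zeta$ gives $\zeta(m_i)\beta=m_i\wedge\iota_\zeta\beta$. Therefore
$$\delta_p\,\zeta(m_i)=\gamma\wedge\iota_\zeta\beta .$$
The right side is holomorphic on $\mathbb C_+$ and has modulus at most $1$. This proves the bounds when $u\in L^1\cap L^2$.

For general $u$, approximate in $\mathcal H^\tau$ and apply Vitali's theorem. Finally, $\delta_p(i\kappa)\to1$ by (2.2). ∎

We extend $m_u$ to the lower half plane by the reality condition. Let $\mathcal N$ be the group of meromorphic maps $f$ on $\mathbb C\setminus\mathbb R$ that satisfy the reality condition and equal $F/\theta$ on $\mathbb C_+$, where $F$ and $\theta$ are bounded and holomorphic, $F(i\kappa)\to I$ and $\theta(i\kappa)\to1$. This group contains $D_-^s$ and every $m_u(x,\cdot)$.

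**3.2 Theorem.** *(i) If $f\in\mathcal N$ extends to an entire function, then $f=I$.*

*(ii) Let $u,v\in\mathcal H^\tau$. Let $h$ be holomorphic on the disk $|\lambda|<R+1$, with $|h|\le M$, and let it satisfy the reality condition. Suppose that $E=m_v(x,\cdot)^{-1}h\,m_u(x,\cdot)$ extends holomorphically to this disk. Then $E$ is bounded on $|\lambda|<R$ by a constant depending only on $R$, $M$ and the $H^\tau$ norms of $u$ and $v$.*

PROOF. Let $\theta$ be holomorphic on $\mathbb C_+$ with $|\theta|\le1$. The mean value inequality for $\log|\theta|$, transferred from the unit disk, reads
$$\int_{\mathbb C_+}\log\frac1{|\theta(\lambda)|}\,\frac{4\kappa^2\,dA}{|\lambda+i\kappa|^4}\le\pi\log\frac1{|\theta(i\kappa)|}.$$
Suppose $E$ is holomorphic on a disk centered at $0$ and satisfies the reality condition. Suppose also that $|E|+|E^{-1}|\le M'/|\theta|$ on the upper half of the disk. Since $|E(\bar\lambda)|=|E(\lambda)^{-1}|$, this controls $E$ on the lower half too. Averaging the subharmonic function $\log|E|$ over a disk of radius $1$ about $\lambda$, we get
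$$\log|E(\lambda)|\le\log M'+C_\kappa(1+|\lambda|)^4\log\frac1{|\theta(i\kappa)|}. \tag{3.2}$$

For (ii), take $\theta=(\delta_u\delta_v)^n$. This is allowed by Theorem 3.1 and $\det m=1$. Then choose $\kappa$ so large that $|\theta(i\kappa)|\ge1/2$.

For (i), (3.2) shows that $f$ has order at most $4$. By Lindelöf's theorem and the reality condition, $f\to I$ in every closed sector that omits the real directions. The Phragmén–Lindelöf principle, applied in the sectors $|\arg(\pm\lambda)|\le\pi/10$, shows that $f$ is bounded. So $f=I$. ∎

## 4. Conservation laws

In this section we show that $\delta_u$ controls the Sobolev norms of $u$. Put
$$\mathcal I_\kappa(u)=\kappa\log\frac1{|\delta_u(i\kappa)|}\ge0 .$$
By (2.1) and (2.2),
$$\mathcal I_\kappa(u)\le C\kappa^{-2s_0}\|u\|_{H^s}^2\quad\text{for large }\kappa. \tag{4.1}$$

Fix an integer $N\ge1$ and a power of two $\kappa_0\ge1$. In sums, $\kappa$ and $K$ run over the powers of two that are at least $\kappa_0$. Define real numbers $c_l$ by
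$$\varphi(t)=t^N\prod_{l=0}^N(1+4^{-l}t)^{-1}=\sum_{l=0}^Nc_l\,(1+4^{-l}t)^{-1}.$$
Then $\sum_lc_l4^{-lq}=0$ for $0\le q<N$. Set
$$\mathcal J_{\kappa_0}=\mathcal I_{\kappa_0},\qquad\mathcal J_\kappa=\sum_lc_l\,\mathcal I_{2^l\kappa}\quad(\kappa>\kappa_0).$$

Let $u_{\kappa_0}$ be the part of $u$ with frequencies $|\omega|\le\kappa_0$. For $K>\kappa_0$ let $u_K$ be the part with $K/2<|\omega|\le K$. A positive weight $W$ is *admissible* if $4^\tau\le W(2\kappa)/W(\kappa)\le4^{N-1}$. We write $\|u\|_W^2=\sum_KW(K)\|u_K\|_{L^2}^2$.

**4.1 Theorem.** *There are $\epsilon_N>0$ and $C_N$ with the following property. If $u\in\mathcal H^\tau$, $\|u\|_{X_{\kappa_0}}\le\epsilon_N$ and $W$ is admissible, then*
$$C_N^{-1}\|u\|_W^2\le\sum_\kappa W(\kappa)\,|\mathcal J_\kappa(u)|\le C_N\|u\|_W^2 .$$
*Infinite values are allowed.*

PROOF. We may assume $\|u\|_W<\infty$. The general case then follows by using the admissible weights $\min(W,M\kappa^{2\tau})$ and letting $M\to\infty$. Put $\epsilon=\|u\|_{X_{\kappa_0}}$.

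*The expansion.* Iterating (2.3) in (2.4) gives $\log\delta_u=\sum_{\ell\ge2}L_\ell(\lambda;u,\dots,u)$. The $\ell$-linear form $L_\ell$ is a sum of at most $C^\ell$ terms, each built from products, projections, the operator $R_\lambda$ and one integration. Put $\Lambda_\ell(\lambda)=\frac{i\lambda}2(L_\ell(\lambda)-L_\ell(-\lambda))$. This is even in $\lambda$, and the reality condition gives $\mathcal I_\kappa=\sum_\ell\Lambda_\ell(i\kappa;u,\dots,u)$. For $\lambda\in\Sigma$,
$$|\Lambda_\ell(\lambda;f_1,\dots,f_\ell)|\le C^\ell|\lambda|\prod_i\|f_i\|_{X_{|\lambda|}}. \tag{4.2}$$
Let $\mathcal J_{\kappa,\ell}$ be the corresponding $\ell$-linear part of $\mathcal J_\kappa$.

*The quadratic term.* By Plancherel's theorem,
$$\Lambda_2(i\kappa;u,u)=\sum_{p\in\Pi}\sum_{j\le p<k}\frac1{a_k-a_j}\int\frac{|\hat u_{jk}|^2}{1+t_{jk}}\,d\omega,\qquad t_{jk}=\frac{\omega^2}{(a_k-a_j)^2\kappa^2}.$$
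For $\kappa>\kappa_0$, the term $\mathcal J_{\kappa,2}$ is the same expression with $\varphi(t_{jk})$ in place of $(1+t_{jk})^{-1}$. So for all $\kappa\ge\kappa_0$,
$$\mathcal J_{\kappa,2}(u)\ge c\|u_\kappa\|_{L^2}^2. \tag{4.3}$$

*Frequency decomposition.* Put $u_{\le K}=\sum_{K'\le K}u_{K'}$, and write
$$\mathcal J_{\kappa,\ell}(u)=\sum_K\big(\mathcal J_{\kappa,\ell}(u_{\le K})-\mathcal J_{\kappa,\ell}(u_{\le K/2})\big).$$
For $K>\kappa_0$, the $K$-th difference is a sum of $\ell$ terms with one argument equal to $u_K$. The form vanishes unless the frequencies can add up to zero. So it vanishes if all the other arguments have frequencies at most $K/2\ell$.

Hence the $K$-th difference is a sum of at most $\ell^2$ terms of the following kind. Every argument is a Fourier truncation of $u$ to a subset of $[-K,K]$, and two arguments have frequencies greater than $K/2\ell$. These two have $L^2$ norm at most $b_{K,\ell}$, where
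$$b_{K,\ell}^2=\sum_{K/2\ell\le K'\le K}\|u_{K'}\|_{L^2}^2 .$$
For $K=\kappa_0$ there is a single term, and all its arguments have $L^2$ norm $b_{K,\ell}$. In both cases (4.2) bounds each term by
$$C^\ell\epsilon^{\ell-2}\min\big(1,(K/\kappa)^{2\sigma}\big)\,b_{K,\ell}^2 .$$
Here and below, powers of $\ell$ are absorbed in $C^\ell$.

*The gain for $\kappa\gg K$.* In such a term, $R_\lambda$ is applied only to functions with frequencies at most $\ell K$. Put $\rho=C\ell K$, with $C\ge1$ large depending on $a$. Then $\Lambda_\ell$ is holomorphic on the whole region $|\lambda|\ge\rho$, and (4.2) holds there. In particular it is a bounded even function on that region, with bound $C^\ell\epsilon^{\ell-2}b_{K,\ell}^2$.

Expand it in powers of $\lambda^{-2}$. The combination $\mathcal J_\kappa$ annihilates the first $N$ terms. By Cauchy's estimates we gain a factor $C(\rho/\kappa)^{2N}$ when $\kappa\ge2\rho$. When $K\le\kappa<2\rho$, the factor $(K/\kappa)^{2N}$ can be inserted at the cost of a power of $\ell$. Altogether,
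$$|\mathcal J_{\kappa,\ell}(u)|\le C^\ell\epsilon^{\ell-2}\sum_K\min\big((K/\kappa)^{2N},(K/\kappa)^{2\sigma}\big)\,b_{K,\ell}^2 .$$

*Summation.* Since $\sigma<\tau$ and $W$ is admissible, the sum over $\kappa$ of $W(\kappa)$ times this minimum is at most $CW(K)$. Also $\sum_KW(K)b_{K,\ell}^2\le C\ell^{2N}\|u\|_W^2$. Therefore
$$\sum_\kappa W(\kappa)|\mathcal J_{\kappa,\ell}(u)|\le C^\ell\epsilon^{\ell-2}\|u\|_W^2\qquad(\ell\ge2).$$
For small $\epsilon$, the terms with $\ell\ge3$ contribute at most $C\epsilon\|u\|_W^2$. Together with (4.3), this proves the theorem. ∎

For $S\subset\mathcal H^s$ put $S^*=\{v\in\mathcal H^\tau\mid\delta_v=\delta_u\text{ for some }u\in S\}$.

**4.2 Corollary.** *(i) If $v\in\mathcal H^\tau$ and $\mathcal I_\kappa(v)\le M\kappa^{-2s_0}$ for $\kappa\ge\kappa_1$, then $\|v\|_{H^\tau}\le C(M,\kappa_1)$.*

*(ii) If $S$ is bounded in $\mathcal H^s$, then so is $S^*$. If $S$ is precompact, then $\|v-v_{\le K}\|_{H^s}\to0$ as $K\to\infty$, uniformly for $v\in S^*$.*

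*(iii) If $v_k$ is bounded in $\mathcal H^s$ and $\delta_{v_k}(i\kappa)\to1$ for all large $\kappa$, then $v_k\to0$ in $\mathcal H^\tau$.*

PROOF. (i) We may assume that $\kappa_1$ is a power of two. Let $\kappa_0\ge\kappa_1$ be the least power of two with $\|v\|_{X_{\kappa_0}}\le\epsilon_1$. Theorem 4.1 with $N=1$ and $W=\kappa^{2\tau}$ gives $\|v\|_W^2\le CM$. If $\kappa_0>\kappa_1$, then by minimality
$$\epsilon_1^2<\|v\|_{X_{\kappa_0/2}}^2\le C\kappa_0^{-1-2\tau}\|v\|_W^2 .$$
So $\kappa_0\le C(M,\kappa_1)$, and (i) follows.

(ii) By (i) and (4.1), $S^*$ is bounded in $\mathcal H^\tau$. Take $N\ge s+2$. By (2.1), one value of $\kappa_0$ serves for all of $S^*$ in Theorem 4.1. So $\|v\|_W\le C\|u\|_W$ whenever $u\in S$ and $\delta_v=\delta_u$. The weight $W=\kappa^{2s}$ gives the first claim. If $S$ is precompact, it is bounded in the norm of some admissible weight with $W(\kappa)\kappa^{-2s}\to\infty$. This gives the second claim.

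(iii) Apply Theorem 4.1 with $N=1$ and $W=\kappa^{2\tau}$, and use (4.1) and dominated convergence. ∎

**4.3 Corollary.** *(i) If $\theta\in\mathcal B^s$, then $\log(1/|\theta(i\kappa)|)\le C\kappa^{-1-2s_0}$ for large $\kappa$.*

*(ii) A potential $u\in\mathcal H^\tau$ lies in $\mathcal H^s$ if and only if $\delta_u\in\mathcal B^s$.*

PROOF. Let $\theta\in\mathcal B$ and $\eta>0$. By Lindelöf's theorem, outside some disk the support of $\nu_\theta$ lies in the region $\operatorname{Im}z\le\eta|\operatorname{Re}z|$. The disk has finite mass. Let $\langle\cdot\rangle_z$ denote the mean over $\zeta$ in the segment from $\bar z$ to $z$. For large $\kappa$ the canonical factorization becomes
$$\kappa\log\frac1{|\theta(i\kappa)|}=2\int\Big\langle\operatorname{Re}\frac1{1+\zeta^2/\kappa^2}\Big\rangle_z\,d\nu_\theta(z).$$
For small $\eta$ the integrand is $O(1)$ on the disk and $O((|z|/\kappa)^{2s_0})$ off it. This proves (i).

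Now take $\theta=\delta_u$, $N\ge s+2$ and $\kappa_0$ large. For $\kappa>\kappa_0$,
$$\mathcal J_\kappa(u)=2\int\langle\operatorname{Re}\varphi(\zeta^2/\kappa^2)\rangle_z\,d\nu_\theta(z).$$
The disk contributes $O(\kappa^{-2N})$. If $\eta$ is small in terms of $N$, then off the disk the integrand is positive and comparable to $\varphi(|z|^2/\kappa^2)$. The sum $\sum_{\kappa>\kappa_0}\kappa^{2s}\varphi(|z|^2/\kappa^2)$ is comparable to $|z|^{2s}$ there. So $\sum\kappa^{2s}|\mathcal J_\kappa(u)|$ is finite exactly when $\delta_u\in\mathcal B^s$. Theorem 4.1 now gives (ii). ∎

## 5. The dressing action

We first show that the dressing is unique and has a closed graph. We then construct it as a limit of solutions of ordinary differential equations.

**5.1 Definition.** Let $u,v\in\mathcal H^\tau$ and $h\in H_+$. We write $v=h\natural u$ if, for every $x$, the function $E(x,\cdot)=m_v(x,\cdot)^{-1}h\,m_u(x,\cdot)$ on $\mathbb C\setminus\mathbb R$ extends to an entire function. The extension then lies in $G_+$.

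**5.2 Lemma.** *Given $h$ and $u$, there is at most one such $v$. If it exists, then $\mu_v^{-1}h\mu_u\in H_+$ and $\delta_v=\delta_u$.*

PROOF. If $v$ and $v'$ both qualify, then $m_{v'}^{-1}m_v$ lies in $\mathcal N\cap G_+$ for each $x$. By Theorem 3.2 (i), $m_v=m_{v'}$. So $v=v'$ by (1.1).

By Theorem 3.2 (ii), the functions $E(x,\cdot)$ form a normal family. Letting $x\to+\infty$ shows that $\mu_v^{-1}h\mu_u$ is entire. Take its leading $p\times p$ minor, for $p\in\Pi$. The corresponding minor of $h$ has no zeros, so $\delta_p(u)/\delta_p(v)$ is entire. The scalar case of Theorem 3.2 (i) shows that it equals $1$. ∎

**5.3 Proposition.** *Let $u_k\to u$ in $\mathcal H^s$, and let $R_k\to\infty$. Let $h_k$ be $a$-diagonal loops, holomorphic on $|\lambda|<R_k$, that satisfy the reality condition and converge locally uniformly to $h\in H_+$. Suppose $v_k\in\mathcal H^\tau$ and $\delta_{v_k}=\delta_{u_k}$. Suppose also that for every $x$ the function $E_k=m_{v_k}^{-1}h_km_{u_k}$ extends holomorphically to $|\lambda|<R_k$. Then $h\natural u$ exists, and $v_k\to h\natural u$ in $\mathcal H^s$.*

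PROOF. By uniqueness, it suffices to prove this along a subsequence. By Corollary 4.2 (ii), we may assume $v_k\to v$ weakly in $\mathcal H^s$. By Lemma 2.2 (i), we may assume $m_{v_k}\to c\,m_v$ for large $\lambda$.

We first note that $c\in\mathcal N$. Indeed, Theorem 3.1 and Vitali's theorem show that $\delta_u\,c\,m_v(0,\cdot)$ extends to a bounded holomorphic function on $\mathbb C_+$. It tends to $I$ at $i\infty$, since (2.2) is uniform in $k$. The reality condition passes to the limit.

By Theorem 3.2 (ii), the $E_k(x,\cdot)$ are locally bounded, uniformly in $k$ and $x$. So they converge to entire functions, locally bounded uniformly in $x$, which extend
$$E(x,\cdot)=m_v(x,\cdot)^{-1}c^{-1}h\,m_u(x,\cdot).$$
Let $x\to-\infty$. Then $c^{-1}h$ is entire, and hence so is $c^{-1}$. Theorem 3.2 (i) gives $c=I$. Thus $v=h\natural u$.

Lemma 5.2 now gives $\delta_v=\delta_u$. Since $\delta_{v_k}=\delta_{u_k}\to\delta_u$, Lemma 2.2 (ii) shows that $\delta_{v_k-v}\to1$ for large $\lambda$. By Corollary 4.2 (iii), $v_k\to v$ in $\mathcal H^\tau$. The high frequency tails are uniformly small by Corollary 4.2 (ii), so the convergence holds in $\mathcal H^s$. ∎

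**5.4 Proposition.** *Let $u\in\mathcal H^s$, and let $\kappa$ be large in terms of $\|u\|_{H^s}$. Let $h_t$, $0\le t\le T$, be a $C^1$ path of $a$-diagonal loops that satisfy the reality condition and are holomorphic on the sphere minus $\{\pm i\kappa\}$. Suppose that $h_0$ is constant in $\lambda$ and that $h_t(\infty)=h_0$. Put $\xi=\dot h_th_t^{-1}$. Then the equation*
$$\dot v=\Big[\frac1{2\pi i}\oint m_v^{-1}\xi\,m_v\,d\lambda,\ a\Big],\qquad v(0)=h_0uh_0^{-1}, \tag{5.1}$$
*where the contour consists of the two circles $|\lambda\mp i\kappa|=\kappa/2$, has a solution in $\mathcal H^\tau$ on $[0,T]$. Moreover $\delta_{v(t)}=\delta_u$, and $m_{v(t)}^{-1}h_tm_u$ extends holomorphically to $\mathbb C\setminus\{\pm i\kappa\}$.*

PROOF. By Corollary 4.2 (ii), we can choose an open ball in $\mathcal H^\tau$ that contains the unit neighborhood of $\{u\}^*$. Take $\kappa$ so large that Proposition 2.1 applies to this ball, on and inside the two circles.

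Put $Q=m_v^{-1}\xi m_v$. Then $Q^\perp\in H^{\sigma+1}\subset H^\tau$, and the right side of (5.1) is skew-Hermitian by the reality condition. So (5.1) is given by a bounded Lipschitz vector field on the ball, and it has a local solution.

For $\lambda\ne\pm i\kappa$ define
$$B(x,\lambda)=\frac1{2\pi i}\oint\frac{Q(x,\zeta)}{\lambda-\zeta}\,d\zeta ,$$
using circles about $\pm i\kappa$ small enough to exclude $\lambda$. Since $Q_x=[Q,a\zeta+v]$, we find $B_x-[B,a\lambda+v]=-\dot v$. Since $\xi$ vanishes at $\lambda=\infty$, Cauchy's formula gives $B\to\xi$ as $x\to-\infty$. By Lemma 2.3,
$$\dot m_v=\xi m_v-m_vB .$$

Let $x\to+\infty$. We get $\dot\mu=\xi\mu-\mu B(+\infty)$, where $B(+\infty)$ is the same integral applied to $\mu^{-1}\xi\mu$. Hence $\operatorname{tr}\pi_pB(+\infty)=\operatorname{tr}\pi_p\xi$, and $\delta_p$ is constant in $t$. So $v(t)$ stays in $\{u\}^*$, and the solution exists on $[0,T]$.

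Finally, $E=m_v^{-1}h_tm_u$ satisfies $\dot E=BE$ and $E|_{t=0}=h_0$. This linear equation extends $E$ to every $\lambda\ne\pm i\kappa$. ∎

**5.5 Proof of Theorem 1.1 (ii).** Put
$$\phi_\kappa(\lambda)=\frac{\kappa^2\lambda}{\kappa^2+\lambda^2}.$$
Given $h\in H_+$, apply Proposition 5.4 to $h_t=h(t\phi_\kappa)$, $0\le t\le1$. As $\kappa\to\infty$, $h\circ\phi_\kappa\to h$ locally uniformly. Proposition 5.3 then shows that $h\natural u$ exists in $\mathcal H^s$.

The group law follows from Definition 5.1 and uniqueness. For continuity, apply Proposition 5.3 to $v_k=h_k\natural u_k$, using Lemma 5.2. The bound on orbits follows from Lemma 5.2 and Corollary 4.2 (ii). ∎

## 6. Positive flows and the moment map

In this section we identify the one-parameter subgroups $e^{-b\lambda^jt}$ with the flows (1.2). The case $j=0$ is conjugation by constants, so we assume $j\ge1$. We write $Q_i=Q_{b,i}$.

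**6.1 Lemma.** *For $u\in\mathcal H^\infty$, the functions $r$ and $d$ have asymptotic expansions in $\lambda^{-1}$ as $\lambda\to\infty$ in $\Sigma$, with the same coefficients in both half planes. The expansions are uniform in $x$ and on bounded subsets of $\mathcal H^\infty$. The coefficient $r_i$ of $r$ is a differential polynomial in $u$ of order less than $i$, without constant term. The coefficients of $d-I$ are sums of iterated integrals from $-\infty$ of the functions $(r_iu)^d$.*

PROOF. The equation $r_x+\lambda[a,r]=u+(ru)^\perp-(ru)^dr$ has a unique formal solution $\sum_{i\ge1}r_i\lambda^{-i}$, and its coefficients have the stated form. The $M$-th partial sum solves the equation up to $O(|\lambda|^{-M})$ in $L^2$. By the contraction property, it differs from $r$ by $O(|\lambda|^{-M})$ in $Y_{|\lambda|}$. Hence $(ru)^d$ has an expansion in $L^1$. Insert it in the series that solves the second equation of (2.3). ∎

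It follows that $u\mapsto[Q_i,a]$ is continuous on $\mathcal H^\infty$, that $Q_i(-\infty)=0$ for $i\ge1$, and that
$$(Q_i)_x=[Q_i,u]+[Q_{i+1},a]. \tag{6.1}$$

**6.2 Proof of the statements on flows in Theorem 1.1 (iii).**

*Existence.* By Theorem 1.1 (ii), $u(t)=e^{-b\lambda^jt}\natural u_0$ is continuous in $\mathcal H^\infty$. Let $v_\kappa(t)$ solve (5.1) for $h_t=\exp(-tb\phi_\kappa^j)$, with initial value $u_0$. These solutions are bounded in $\mathcal H^\infty$ by Corollary 4.2. By Proposition 5.3 they converge to $u(t)$ in $\mathcal H^\infty$ for each $t\ge0$.

On the contour, $|\phi_\kappa|\le C\kappa$ and $m^{-1}bm=\sum_{i\le j+1}Q_i\lambda^{-i}+O(\kappa^{-j-2})$. The term $Q_0=b$ commutes with $a$. For $1\le i\le j+1$, the residue theorem gives
$$-\frac1{2\pi i}\oint\phi_\kappa^j\lambda^{-i}\,d\lambda=\operatorname{Res}_{0}\big(\phi_\kappa^j\lambda^{-i}\big)=\begin{cases}1,&i=j+1,\\0,&i\le j.\end{cases}$$
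Hence $\dot v_\kappa=[Q_{j+1}(v_\kappa),a]+O(\kappa^{-1})$, uniformly in $x$ and $t$. Integrate in $t$ and let $\kappa\to\infty$ to obtain (1.2). For $t<0$, replace $b$ by $-b$.

*Uniqueness.* Let $u(t)$ be any solution in $C^1(\mathbb R,\mathcal H^\infty)$. By (6.1), the polynomial $B=-\sum_{i\le j}Q_i\lambda^{j-i}$ satisfies the hypotheses of Lemma 2.3 with $\xi=-b\lambda^j$. So $E=m_{u(t)}^{-1}e^{-b\lambda^jt}m_{u_0}$ solves $\dot E=BE$ with initial value $I$, and $E$ is entire. Thus $u(t)=e^{-b\lambda^jt}\natural u_0$.

*Decay.* From (1.2) and (6.1) we get $\partial_t|u|^2=2\partial_x\operatorname{tr}(aQ_{j+1})$. Moreover,
$$\operatorname{tr}(a\,m^{-1}bm)-\operatorname{tr}(ab)=\operatorname{tr}\big(d^{-1}bd\,((I+r)a(I+r)^{-1}-a)\big)$$
has no term linear in $r$. So $|\operatorname{tr}(aQ_{j+1})|\le C\sum_{i\le j}|\partial_x^iu|^2$ along the orbit.

Let $\rho=(1+x^2)^{1/2}(1+\eta x^2)^{-1/2}$, with $0<\eta\le1$. Then $\rho$ is bounded, $\rho\ge1$, and $|\rho_x|\le C$ uniformly in $\eta$. For an integer $k\ge1$, interpolation on unit intervals gives
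$$\int\rho^{2k-1}|\partial_x^iu|^2\le C\int\rho^{2k}|u|^2+C\|u\|_{H^{2ki}}^2 .$$
Therefore
$$\Big|\frac d{dt}\int\rho^{2k}|u|^2\Big|\le C\Big(1+\int\rho^{2k}|u|^2\Big).$$
Apply Gronwall's inequality and let $\eta\to0$. If $u_0$ is Schwartz, then all moments of $|u(t)|^2$ are finite. Since $u(t)\in\mathcal H^\infty$, it is Schwartz. ∎

Corollary 1.2 follows at once.

We turn to the Poisson structure. The symplectic form is
$$w(v_1,v_2)=\int\operatorname{tr}\big(-\operatorname{ad}(a)^{-1}(v_1)\,v_2\big)\,dx.$$
For Laurent series, let $\langle f,g\rangle$ be the coefficient of $\lambda^{-1}$ in $\operatorname{tr}(fg)$, and let $f_-$ be the sum of the negative powers in $f$. In these expressions $\mu$ stands for its asymptotic series. For $\xi=b\lambda^j$ put $\tilde\xi(u)=[Q_{b,j+1},a]$, and extend linearly to polynomials with coefficients in $\mathcal U_a$.

**6.3 Proposition.** *For all $u,v\in\mathcal S_{1,a}$, all such polynomials $\xi,\eta$, and all $h\in H_+$:*

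*(i) $w(\tilde\xi,v)=\langle d\mu(v)\,\mu^{-1},\xi\rangle$.*

*(ii) $h\mu_u\in\mu_{h\natural u}H_+$.*

*(iii) $w(\tilde\xi,\tilde\eta)=-\langle(\mu^{-1}\eta\mu)_-,\ \mu^{-1}\xi\mu\rangle$.*

These say that $\mu$ generates the flows, is equivariant, and is a Poisson map. They are the conditions for a moment map in the sense of Lu [Lu], as used in [TU1].

PROOF. Let $\dot m$ be the variation of $m$ in the direction $v$. By (1.1), $((\dot mm^{-1})^d)_x=(mvm^{-1})^d$. Hence
$$\operatorname{tr}(\xi\,d\mu(v)\mu^{-1})=\int\operatorname{tr}(m^{-1}\xi m\,v)\,dx.$$
The coefficient of $\lambda^{-1}$ gives (i). Part (ii) is in Lemma 5.2.

Along the flow of $\tilde\eta$, let $x\to+\infty$ in Lemma 2.3, with $B$ as in 6.2. This gives $d\mu(\tilde\eta)=-\mu(\mu^{-1}\eta\mu)_-$. Now (iii) follows from (i). ∎

**6.4 Proof of Theorem 1.3.** Take $u=qe_{1n}-\bar qe_{n1}$, where the $e_{jk}$ are the matrix units. The second flow defined by $a$ becomes
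$$q_t=\frac i{a_1-a_n}\big(q_{xx}+2|q|^2q\big).$$
Choose $\hat q_0$ smooth, positive on $(1,4)$ and zero elsewhere. Then $\int|q_0|^2q_0>0$, so $\int q(x,t_0)\,dx\ne0$ for some $t_0>0$. The rescaled solutions $q_\kappa=\kappa q(\kappa x,\kappa^2t)$ satisfy
$$\|q_\kappa(0)\|_{H^s}^2\le C\kappa^{1+2s}\|q_0\|_{L^2}^2,\qquad\|q_\kappa(t_0/\kappa^2)\|_{H^s}^2\ge c\int_{|\omega|<c\kappa}(1+\omega^2)^s\,d\omega,$$
where $c>0$ depends on $q_0$.

If $s<-1/2$, let $\kappa\to\infty$. The data tend to $0$ and the solutions do not. If $s=-1/2$, take $q_0$ small and then $\kappa$ large. The second integral diverges. ∎

## 7. Scattering cosets

It remains to prove Theorem 1.1 (i). We solve the inverse problem for rational data, with an estimate, and then pass to a weak limit. We write $P[\cdot]$ for the Poisson integral on $\mathbb C_+$.

**7.1 Lemma.** *$D_-^s$ is a group. It contains $G_-^m$, and it contains $m_u(x,\cdot)$ for every $u\in\mathcal H^s$ and every $x$.*

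PROOF. For an invertible matrix $g$ put
$$\ell(g)=\log\frac{|g|}{\sqrt n\,|\det g|^{1/n}}.$$
In terms of singular values, $\ell(g)$ is comparable to $\min(t,t^2)$, where $t$ is the logarithm of the condition number of $g$. Hence $\ell(g_1g_2)\le C(\ell(g_1)+\ell(g_2))$ and $\ell(g^{-1})\le C\ell(g)$.

Let $F_1/\theta_1$ and $F_2/\theta_2$ lie in $D_-^s$, and put $\Delta=\det F_1\det F_2\in\mathcal B^s$. We have $\ell(F_i)\le\log(1/|\Delta|)$. Let $G$ be $F_1F_2$ or the adjugate of $F_1$. Then $|\det G|\le1$, and $\ell(G)\le k\log(1/|\Delta|)$ for an integer $k$ depending only on $n$. So $|\Delta^kG|^2\le n$. Since $\mathcal B^s$ is closed under products, $D_-^s$ is closed under products and inverses.

For $g\in G_-^m$, take for $\theta$ a finite Blaschke product that cancels the poles of $g$ in $\mathbb C_+$. For $m_u$, take $\theta=\delta_u$, and use Theorem 3.1 and Corollary 4.3 (ii). ∎

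The next lemma uses the existence of pure solitons, in the following form ([TU1, Theorems 6.2 and 6.5]; see also [TU2]). *For each $g\in G_-^m$ there are $u\in\mathcal S_{1,a}$ and a solution $M$ of (1.1) with $M(0,\cdot)=g$, such that $M$ is rational in $\lambda$ and is bounded in $x$ for all $\lambda$ outside a finite set.*

**7.2 Lemma.** *Let $F$ be a rational matrix function with no poles in $\overline{\mathbb C_+}$ and with $F(\infty)=I$. There is a potential $u\in L^1\cap L^2$ such that $m_u(0,\cdot)F^{-1}$ is $a$-diagonal on $\mathbb C_+$ and, for $p\in\Pi$,*
$$\log\frac1{|\delta_p(u)|}\le\log\frac1{|\det F|}+\frac12P\big[\,|F|^2-n\,\big]\quad\text{on }\mathbb C_+. \tag{7.1}$$

PROOF. Write $F^\dagger(\lambda)=F(\bar\lambda)^*$. Gaussian elimination over the field of rational functions gives $FF^\dagger=UDU^\dagger$. Here $U$ is upper unipotent, $D$ is diagonal and non-negative on $\mathbb R$, and both equal $I$ at $\infty$. A rational function that is non-negative on $\mathbb R$ has the form $\gamma\gamma^\dagger$. So $FF^\dagger=V_+V_+^\dagger$, with $V_+$ rational and upper triangular and $V_+(\infty)=I$.

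Then $g_+=V_+^{-1}F$ lies in $G_-^m$. In the same way $F=V_-g_-$, with $V_-$ lower triangular and $g_-\in G_-^m$.

Let $u_\pm$ and $M_\pm$ be the solitons given by $g_\pm$. For $\pm x>0$ put
$$u=u_\pm,\qquad M=e^{-a\lambda x}V_\pm e^{a\lambda x}M_\pm .$$
Then $M$ is continuous at $x=0$, where it equals $F$, and it solves (1.1). By triangularity it is bounded in $x$ for large $\lambda\in\mathbb C_+$. Proposition 2.1 gives the first claim.

Let $F_1,\dots,F_n$ be the rows of $F$. Take $\alpha$ and $\beta$ at $x=0$ from the proof of Theorem 3.1. By the first claim,
$$F_1\wedge\dots\wedge F_p=c_-\alpha,\qquad F_{p+1}\wedge\dots\wedge F_n=c_+\beta$$
for scalar functions $c_\pm$. These are bounded and holomorphic, because $\alpha$ and $\beta$ are continuous and nowhere zero on $\overline{\mathbb C_+}\cup\{\infty\}$. Also $\det F=c_-c_+\delta_p$. On $\mathbb R$, (3.1) and Hadamard's inequality give
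$$\log|c_-c_+|\le\sum_i\log|F_i|\le\tfrac12\big(|F|^2-n\big).$$
Since $\log|c_-c_+|$ is subharmonic and bounded above, (7.1) follows. ∎

**7.3 Proof of Theorem 1.1 (i).**

*Injectivity.* The first flow defined by $a$ is translation. By continuity, $e^{-a\lambda x}\natural u=u(\cdot+x)$ for all $u\in\mathcal H^s$. Hence
$$\Phi_u(x)=m_u(0,\cdot)^{-1}e^{a\lambda x}m_u(x,\cdot)\in G_+ .$$
Suppose $m_v(0,\cdot)=c\,m_u(0,\cdot)$ with $c\in H_-^s$. Then $m_v^{-1}c\,m_u=\Phi_v^{-1}\Phi_u$ lies in $\mathcal N\cap G_+$ for every $x$. So $m_v=c\,m_u$ by Theorem 3.2 (i). Letting $x\to-\infty$ gives $c=I$, and then $u=v$.

*Surjectivity.* Let $f=F/\theta\in D_-^s$. Put $G=F-I$ and $\varepsilon=1+2s_0\in(0,1]$. We first show that
$$P[|G|^2](i\kappa)\le C\kappa^{-\varepsilon}\quad\text{for large }\kappa. \tag{7.2}$$
Expand $F=\sum_k A_kz^k$ in the variable $z=(\lambda-i\kappa)/(\lambda+i\kappa)$. Parseval's identity, the inequality $|A_0|^2\ge n|\det A_0|^{2/n}$ and Corollary 4.3 (i) give
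$$\sum_{k\ge1}|A_k|^2\le n-|A_0|^2\le2\log\frac1{|\det F(i\kappa)|}\le C\kappa^{-\varepsilon}.$$
Since $|A_1|=2\kappa|F'(i\kappa)|$, integrating from $i\infty$ gives $|G(i\kappa)|\le C\kappa^{-\varepsilon/2}$. This proves (7.2).

Next we approximate $F$. For $0<\eta<1$, the function $(\lambda+i)\,G(\lambda+i\eta)(1-i\eta\lambda)^{-2}$ is continuous on $\overline{\mathbb C_+}\cup\{\infty\}$. So it is a uniform limit of polynomials in $(\lambda-i)/(\lambda+i)$. Hence there is a rational function $G_\eta$, with no poles in $\overline{\mathbb C_+}$, such that
$$\Big|G_\eta(\lambda)-\frac{G(\lambda+i\eta)}{(1-i\eta\lambda)^2}\Big|\le\frac\eta{|\lambda+i|}\quad\text{on }\overline{\mathbb C_+}.$$
As $\eta\to0$, the $G_\eta$ converge boundedly to $G$ on $\mathbb C_+$ and almost everywhere on $\mathbb R$. They satisfy (7.2) uniformly in $\eta$, since $P[|G(\cdot+i\eta)|^2](i\kappa)\le P[|G|^2](i\kappa+i\eta)$ by subharmonicity.

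Let $u_\eta$ be the potential that Lemma 7.2 assigns to $F_\eta=I+G_\eta$. At $\lambda=i\kappa$, with $\kappa$ large, the right side of (7.1) equals
$$-\log|\det(I+G_\eta)|+\operatorname{Re}\operatorname{tr}G_\eta+\tfrac12P[|G_\eta|^2].$$
The linear terms cancel, and $|G_\eta|^2\le P[|G_\eta|^2]$. So this is at most $C\kappa^{-\varepsilon}$. Thus $\mathcal I_\kappa(u_\eta)\le C\kappa^{-2s_0}$, and by Corollary 4.2 (i) the $u_\eta$ are bounded in $\mathcal H^\tau$.

Let $u$ be a weak limit along a sequence $\eta\to0$. By Lemma 2.2 (i), $m_u(0,\cdot)F^{-1}$ is $a$-diagonal.

It remains to show that $u\in\mathcal H^s$. Since $|F|^2\le n$, (7.1) and bounded convergence give
$$\liminf_{\eta\to0}|\delta_p(u_\eta)|\ge|\det F|\quad\text{on }\mathbb C_+ .$$
By Vitali's theorem, Lemma 2.2 (ii) holds on all of $\mathbb C_+$. As $|\delta_p(u_\eta-u)|\le1$, we obtain $|\delta_p(u)|\ge|\det F|$. So $\det F/\delta_p(u)\in\mathcal B$, and therefore $\nu_{\delta_p(u)}\le\nu_{\det F}$. Thus $\delta_u\in\mathcal B^s$, and $u\in\mathcal H^s$ by Corollary 4.3 (ii). By Lemma 7.1, $m_u(0,\cdot)f^{-1}\in H_-^s$. ∎

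**7.4 Corollary.** *Right multiplication on cosets defines a transitive action of $D_-^s$ on $\mathcal H^s$. For every $f\in D_-^s$ and every $x$ there is a unique factorization*
$$f^{-1}e^{a\lambda x}=E(x)M(x)^{-1},\qquad E(x)\in G_+,\quad M(x)\in D_-^s .$$

PROOF. The first statement restates Theorem 1.1 (i). For the second, write $f=c\,m_u(0,\cdot)$ with $c\in H_-^s$, and take $E=\Phi_u$ and $M=c\,m_u$. Uniqueness is Theorem 3.2 (i). ∎

**7.5 Remark.** On generic Schwartz potentials, the coset of $m_u(0,\cdot)$ is represented by the same loops as the scattering coset of [TU1]. The subgroup $G_-^m$ acts there by Bäcklund transformations. So Corollary 7.4 extends these transformations, and the factorization on which they rest, to all of $\mathcal H^s$.

## References

[Ad] Adams, J., Well-posedness for the NLS hierarchy, *J. Evol. Equ.* **24** (2024), Paper No. 88.

[ABOT] Alexis, M., Becker, L., Oliveira e Silva, D., Thiele, C., An $SU(2n)$-valued nonlinear Fourier transform, arXiv:2601.03987.

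[BC] Beals, R., Coifman, R.R., Scattering and inverse scattering for first order systems, *Comm. Pure Appl. Math.* **37** (1984), 39–90.

[BDT] Beals, R., Deift, P., Tomei, C., *Direct and Inverse Scattering on the Line.* Amer. Math. Soc., 1988.

[BL] Brezis, H., Lieb, E., A relation between pointwise convergence of functions and convergence of functionals, *Proc. Amer. Math. Soc.* **88** (1983), 486–490.

[FKKS] Fritzsche, B., Kaashoek, M.A., Kirstein, B., Sakhnovich, A.L., Skew-selfadjoint Dirac systems with rational rectangular Weyl functions: explicit solutions of direct and inverse problems and integrable wave equations, arXiv:1501.00395.

[Ga] Garnett, J.B., *Bounded Analytic Functions.* Academic Press, 1981.

[Gr] Grünrock, A., On the hierarchies of higher order mKdV and KdV equations, *Cent. Eur. J. Math.* **8** (2010), 500–536.

[HKV] Harrop-Griffiths, B., Killip, R., Vişan, M., Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$, *Forum Math. Pi* **12** (2024), e6.

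[KV] Killip, R., Vişan, M., KdV is well-posed in $H^{-1}$, *Ann. of Math.* **190** (2019), 249–305.

[KVZ] Killip, R., Vişan, M., Zhang, X., Low regularity conservation laws for integrable PDE, *Geom. Funct. Anal.* **28** (2018), 1062–1090.

[Ki] Kishimoto, N., A remark on norm inflation for nonlinear Schrödinger equations, *Commun. Pure Appl. Anal.* **18** (2019), 1375–1402.

[KKL] Klaus, F., Koch, H., Liu, B., Well-posedness for the KdV hierarchy, preprint, 2023.

[KT] Koch, H., Tataru, D., Conserved energies for the cubic nonlinear Schrödinger equation in one dimension, *Duke Math. J.* **167** (2018), 3207–3313.

[KWXZ] Kotani, S., Wang, Y., Xu, J., Zhang, S., Global flows for the cubic nonlinear Schrödinger equation without decay assumptions, arXiv:2609.23324.

[Li] Liu, J., $L^2$-Sobolev space bijectivity of the inverse scattering of a $3\times3$ AKNS system, arXiv:1807.05690.

[Lu] Lu, J.-H., Momentum mappings and reduction of Poisson actions, *Math. Sci. Res. Inst. Publ.* **20** (1991), 209–226.

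[TU1] Terng, C.L., Uhlenbeck, K., Poisson actions and scattering theory for integrable systems, *Surveys in Differential Geometry* **4** (1998), 315–402. Theorem numbers refer to the 1997 arXiv version.

[TU2] Terng, C.L., Uhlenbeck, K., Bäcklund transformations and loop group actions, *Comm. Pure Appl. Math.* **53** (2000), 1–75.

[Ts] Tsai, Y.-J., $SU(2)$ nonlinear Fourier transform, thesis, UCLA, 2005.

[Zh1] Zhou, X., Direct and inverse scattering transforms with arbitrary spectral singularities, *Comm. Pure Appl. Math.* **42** (1989), 895–938.

[Zh2] Zhou, X., $L^2$-Sobolev space bijectivity of the scattering and inverse scattering transforms, *Comm. Pure Appl. Math.* **51** (1998), 697–731.
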